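\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\rd}{{\,\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Sch}{{\mathfrak S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\im}{\mathrm{Im}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{Endpoint Strichartz estimates for orthonormal systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the endpoint Strichartz estimate for orthonormal systems conjectured by Frank, Lewin, Lieb and Seiringer \cite{FLLS} in all dimensions $d\geq 2$, and we show that the critical summability exponent is attained beyond their endpoint. The same method, which has a parallel in the localized Birman--Schwinger bounds of Cuenin \cite{Cu}, gives the exact range of summability exponents for the wave equation in dimensions $d\geq 3$.
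\end{abstract}

\maketitle

\section{Introduction and main results}

Strichartz estimates for orthonormal systems $(f_i)$ in $L^2(\R^d)$ go back to Frank, Lewin, Lieb and Seiringer \cite{FLLS}, who studied the inequality
\begin{align}\label{ONS}
\Big\|\sum_i\nu_i|\e^{\I t\Delta}f_i|^2\Big\|_{L^p_tL^q_x}\leq C\|\nu\|_{\ell^\beta},\qquad \frac2p+\frac dq=d.
\end{align}
For $\beta=1$ this is the classical Strichartz estimate \cite{KT}, and the problem is to make $\beta$ as large as possible. By \cite{FLLS} and the work of Frank and Sabin \cite{FS1}, the largest exponent is $\beta=2q/(q+1)$ as long as $q<(d+1)/(d-1)$. For the remaining values of $q$, the inequality holds if $\beta<p$ and fails if $\beta>p$ \cite{FS2}.

This leaves the critical exponent $\beta=p$. At the endpoint $q=(d+1)/(d-1)$ the inequality with $\beta=p$ is false, and it was conjectured in \cite{FLLS} that it becomes true if $\ell^p$ is replaced by the Lorentz space $\ell^{p,1}$. Bez, Hong, Lee, Nakamura and Sawano \cite{BHLNS} disproved this for $d=1$ by means of Besicovitch sets. To our knowledge, the conjecture for $d\geq2$ has remained open, and so has the case $\beta=p$ for larger $q$. Our first result settles both questions.

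\begin{theorem}\label{thm main}
Let $d\geq2$, $2/p+d/q=d$ and $\frac{d+1}{d-1}\leq q<\frac{d}{d-2}$. Then there exists $C_{d,q}>0$ such that every orthonormal system $(f_i)$ in $L^2(\R^d)$ and every sequence $\nu$ satisfy
\begin{align}\label{main}
\Big\|\sum_i\nu_i|\e^{\I t\Delta}f_i|^2\Big\|_{L^p_tL^q_x}\leq C_{d,q}
\begin{cases}
\|\nu\|_{\ell^{p,1}}&\mbox{if } q=\frac{d+1}{d-1},\\[2pt]
\|\nu\|_{\ell^{p}}&\mbox{if } q>\frac{d+1}{d-1}.
\end{cases}
\end{align}
\end{theorem}

Here $d/(d-2)=\infty$ if $d=2$, and $\|\nu\|_{\ell^{p,1}}=\sum_{i\geq1}i^{1/p-1}\nu_i^*$, where $\nu^*$ is the decreasing rearrangement of $|\nu|$. Both cases are sharp; see Examples \ref{ex translation} and \ref{ex Lorentz}. Together with the results quoted above, Theorem \ref{thm main} determines all $(p,q,\beta)$ for which \eqref{ONS} holds when $d\geq2$.

For the wave equation not even the supremum of the admissible exponents $\beta$ seems to be known. With $|D|=\sqrt{-\Delta}$, the inequality in question is
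\begin{align}\label{wave}
\Big\|\sum_i\nu_i\big|\e^{\I t|D|}|D|^{-s}f_i\big|^2\Big\|_{L^p_tL^q_x}\leq C\|\nu\|_{\ell^\beta},\qquad 2s=d-\frac1p-\frac dq.
\end{align}
It was studied in \cite{FS1} and by Bez, Lee and Nakamura \cite{BLN}. We refer to Bez, Kinoshita and Shiraki \cite{BKS2} for a survey and a conjecture about the cases left open.

\begin{theorem}\label{thm wave}
Let $d\geq3$, $1<p,q<\infty$, $2/p+(d-1)/q\leq d-1$ and $\beta\geq 1$. Then \eqref{wave} holds for all orthonormal systems and all $\nu$ if and only if
\begin{align*}
\beta\leq p\quad\mbox{and}\quad\beta<\frac{d}{d-2s}.
\end{align*}
\end{theorem}

For instance, if $d=3$ and $p=q=2$, the range $\beta\leq4/3$ of \cite{FS1} is improved to the optimal range $\beta<3/2$. We do not treat the wave equation for $d=2$, nor the boundary case $q=\infty$.

The proof has a parallel in eigenvalue bounds for slowly decaying complex potentials. Extending a result of Davies and Nath \cite{DN}, Cuenin \cite{Cu} estimated the Birman--Schwinger operator without discarding the factor $\e^{-\eps|x-y|}$ that the resolvent kernel acquires off the real axis. Complex interpolation and Schur's test then give a bound in which the potential is localized at scale $1/\eps$. The dual form of \eqref{ONS} concerns the Birman--Schwinger operator of $-\I\partial_t-\Delta$ \emph{on} the real axis, where there is no such factor. We introduce it by moving the spectral parameter a distance $\eps$ into the complex plane, and we estimate the resulting error by complex interpolation and Schur's test. The distance $\eps$ is chosen separately for each pair of level sets of the potential, in such a way that distant levels interact weakly. Decomposing into level sets is an idea of Cwikel \cite{Cw}, and the decay between distant levels plays the role of the off-diagonal decay in Keel and Tao \cite{KT}.

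Let us also mention some related results. For Sobolev data, \eqref{ONS} is treated in \cite{BHLNS}, and the critical exponent was reached by Feng, Song and Wu \cite{FSW} in an open region that requires positive regularity. The case $q=\infty$ is studied in \cite{BKS1}. Hilbert--Schmidt bounds that exploit the geometry of the wave kernel were used for maximal estimates by Kinoshita, Ko and Shiraki \cite{KKS}.

\section{Proof of Theorem \ref{thm main}}

For a bounded operator $G$ let $n(\lambda,G)$ be the rank of $\one_{(\lambda,\infty)}(|G|)$, and let $\Sch^\alpha$ denote the Schatten classes. We recall that $n$ is additive over orthogonal sums, and that
\begin{align*}
&n(\lambda_1+\lambda_2,G_1+G_2)\leq n(\lambda_1,G_1)+n(\lambda_2,G_2),\qquad n(\lambda,G)\leq\lambda^{-\alpha}\|G\|_{\Sch^\alpha}^\alpha,\\
&n(\lambda\|B\|,GB)\leq n(\lambda,G)=n(\lambda^2,GG^*)=n(\lambda^2,G^*G).
\end{align*}
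Constants implicit in $\lesssim$ depend only on the dimension and the exponents.

If $E\subset\R\times\R^d$, we write $E(t)=\{x:(t,x)\in E\}$. A potential is called \emph{simple} if it is a finite sum $V=\sum_{j\in\Z}2^j\one_{E_j}$ with disjoint bounded measurable sets $E_j\subset\R\times\R^d$. In this case we set
\begin{align*}
[V]_{r,\kappa}:=\sum_j2^{jr}\int_\R|E_j(t)|^\kappa\rd t.
\end{align*}
Since $\ell^1\subset\ell^\kappa$ for $\kappa\geq1$, we have
\begin{align}\label{modular}
[V]_{r,\kappa}\leq\|V\|_{L^r_tL^a_x}^r,\qquad a=r/\kappa,\quad\kappa\geq1.
\end{align}

Let $\mathcal K$ be a separable Hilbert space ($\mathcal K=\mathbb C$ except in one step of Section \ref{sec wave}), and let $U(t):L^2(\R^d)\to L^2(\R^d;\mathcal K)$ be a strongly continuous family of contractions. Define
\begin{align*}
T_V:=\int_\R U(t)^*V(t)U(t)\rd t.
\end{align*}
If $(f_i)$ is orthonormal, $\nu_i\geq0$, and $V\geq 0$, then Ky Fan's maximum principle gives
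\begin{align}\label{duality}
\iint V\sum_i\nu_i|U(t)f_i|^2\rd x\rd t=\sum_i\nu_i\langle f_i,T_Vf_i\rangle\leq\sum_i\nu_i^*\mu_i(T_V),
\end{align}
where $\mu_i(T_V)$ are the singular values in decreasing order. For every measurable $V\geq0$ there is an increasing sequence of simple potentials whose limit lies between $V/2$ and $V$. Hence, with $r=p'$ and $a=q'$, the two cases of \eqref{main} follow by duality from the bounds
\begin{align}\label{dual bounds}
n(\lambda,T_V)\lesssim\lambda^{-r}\|V\|^r_{L^r_tL^a_x}\qquad\mbox{and}\qquad\|T_V\|_{\Sch^r}\lesssim\|V\|_{L^r_tL^a_x}
\end{align}
for simple $V$, respectively. By monotone convergence such bounds extend to all $V\geq0$. They then extend to complex $V$, because $T_V=A^*\sgn(V)A$, where $Af=|V|^{1/2}U(t)f$ satisfies $A^*A=T_{|V|}$.

We will deduce \eqref{dual bounds} from the following general estimate.

\begin{proposition}\label{prop main}
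Let $\sigma>0$ and $0<\theta\leq1$. Suppose that for $t\neq t'$ and all bounded measurable $X,Y\subset\R^d$,
\begin{align}\label{dispersive}
\|\one_XU(t)U(t')^*\one_Y\|_{\Sch^2}\leq C_0\big(|t-t'|^{-\sigma}|X|^{\frac12}|Y|^{\frac12}\big)^\theta.
\end{align}
Let $\kappa>0$, put $r=1+\sigma\kappa$ and $\alpha=\kappa/\theta$, and assume that $2\leq\alpha<r$. Then
\begin{align*}
n(\lambda,T_V)\lesssim C_0^\alpha\lambda^{-r}[V]_{r,\kappa}
\end{align*}
for all $\lambda>0$ and all simple $V$.
\end{proposition}

For $\eps\geq0$ and $F\in L^2(\R\times\R^d;\mathcal K)$ set
\begin{align*}
(K_\eps F)(t):=\int_\R\e^{-\eps|t-t'|}U(t)U(t')^*F(t')\rd t'.
\end{align*}
The operator $K_0$ will only appear between cutoffs to bounded sets. If $U(t)=\e^{\I t\Delta}$ and $\eps>0$, then $K_\eps=2\,\im\,(-\I\partial_t-\Delta-\I\eps)^{-1}$. For simple $V$ we have $T_V=A^*A$ and $AA^*=V^{1/2}K_0V^{1/2}$, so that
\begin{align}\label{BS}
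n(\lambda,T_V)=n(\lambda,V^{\frac12}K_0V^{\frac12}).
\end{align}

\begin{lemma}[Damping]\label{lemma damping}
If $\eps>0$, then $0\leq K_\eps\leq2/\eps$.
\end{lemma}

\begin{proof}
We have $K_\eps=\mathbf U\,C_\eps\mathbf U^*$, where $(\mathbf Ug)(t)=U(t)g(t)$ is a contraction and $C_\eps$ is convolution in time with $\e^{-\eps|t|}$. The symbol of $C_\eps$ is $2\eps/(\omega^2+\eps^2)\in(0,2/\eps]$.
\end{proof}

The next lemma is a variant of Russo's inequality \cite{Ru}.

\begin{lemma}[Schur's test]\label{lemma Schur}
Let $h,w_1,w_2\geq0$ be bounded functions on $\R$, with $w_1,w_2$ compactly supported. Let $G$ be an integral operator in $t$ whose operator-valued kernel satisfies $\|G(t,t')\|_{\Sch^2}\leq w_1(t)h(t-t')w_2(t')$. Then, for $2\leq\alpha<\infty$,
\begin{align*}
\|G\|_{\Sch^\alpha}\leq\|h\|_{L^{\alpha'}}\|w_1\|_{L^{2\alpha}}\|w_2\|_{L^{2\alpha}}.
\end{align*}
\end{lemma}

\begin{proof}
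For $0\leq\re\,\zeta\leq1$ let $G_\zeta$ have the kernel
\begin{align*}
G_\zeta(t,t')=w_1(t)^{\frac{\alpha\zeta}2-1}\,h(t-t')^{\alpha'(1-\frac\zeta2)-1}\,w_2(t')^{\frac{\alpha\zeta}2-1}\,G(t,t'),
\end{align*}
understood to be zero where $G(t,t')=0$. This is a bounded analytic family of Hilbert--Schmidt operators, and $G_{2/\alpha}=G$. If $\re\,\zeta=0$, then $\|G_\zeta\|\leq\|h\|_{L^{\alpha'}}^{\alpha'}$ by the ordinary Schur test. If $\re\,\zeta=1$, then by Young's inequality
\begin{align*}
\|G_\zeta\|_{\Sch^2}^2\leq\iint w_1(t)^\alpha h(t-t')^{\alpha'}w_2(t')^\alpha\rd t\rd t'\leq\|h\|_{L^{\alpha'}}^{\alpha'}\|w_1\|_{L^{2\alpha}}^\alpha\|w_2\|_{L^{2\alpha}}^\alpha.
\end{align*}
The claim follows by complex interpolation in Schatten classes \cite[Ch.~2]{Si}.
\end{proof}

We now work under the assumptions of Proposition \ref{prop main}. Fix an integer $N\geq\sigma$, and define $c_1,\dots,c_N$ by $1=\sum_{m=1}^Nc_my^m+(1-y)^N$. Note that $\sum_m|c_m|\leq2^N$. For bounded $E\subset\R\times\R^d$ put $M(E)=\int|E(t)|^\kappa\rd t$.

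\begin{lemma}[Localization]\label{lemma localization}
Let $E,F\subset\R\times\R^d$ be bounded, $\eta\geq0$ and $\eps>0$. Then
\begin{align}\label{splitting}
\one_EK_\eta\one_F=\sum_{m=1}^Nc_m\one_EK_{\eta+m\eps}\one_F+G,\qquad\|G\|_{\Sch^\alpha}^\alpha\lesssim C_0^\alpha\eps^{r-\alpha}\sqrt{M(E)M(F)}.
\end{align}
Moreover, uniformly in $\eta\geq0$,
\begin{align}\label{one level}
n(\lambda,\one_EK_\eta\one_E)\lesssim C_0^\alpha\lambda^{-r}M(E).
\end{align}
\end{lemma}

\begin{proof}
The kernel of $G$ is that of $\one_EK_\eta\one_F$ multiplied by $(1-\e^{-\eps|t-t'|})^N$. This factor is at most $\min(1,\eps|t-t'|)^{\sigma\theta}$. By \eqref{dispersive}, Lemma \ref{lemma Schur} applies with
\begin{align*}
h(t)=C_0\min(\eps,|t|^{-1})^{\sigma\theta},\qquad w_1(t)=|E(t)|^{\frac\theta2},\qquad w_2(t)=|F(t)|^{\frac\theta2}.
\end{align*}
The assumption $r>\alpha$ is equivalent to $\sigma\theta\alpha'>1$. Hence $h\in L^{\alpha'}$, and $\|h\|_{L^{\alpha'}}^\alpha$ is a constant multiple of $C_0^\alpha\eps^{r-\alpha}$. Since $\|w_1\|_{L^{2\alpha}}^{2\alpha}=M(E)$, and likewise for $w_2$, we obtain \eqref{splitting}.

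To prove \eqref{one level}, take $F=E$ and $\eps=2^{N+2}/\lambda$. By Lemma \ref{lemma damping} the sum in \eqref{splitting} has norm at most $\lambda/2$. Therefore the left side of \eqref{one level} is at most $n(\lambda/2,G)\lesssim C_0^\alpha\lambda^{-\alpha}\eps^{r-\alpha}M(E)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop main}]
Put $Q_j=C_0^\alpha2^{jr}M(E_j)$, so that $\sum_jQ_j=C_0^\alpha[V]_{r,\kappa}$. For $l\geq0$ let
\begin{align*}
G_{j,l}=2^{j-\frac l2}\one_{E_j}K_0\one_{E_{j-l}},\qquad G_l=\sum_jG_{j,l}.
\end{align*}
Then $V^{1/2}K_0V^{1/2}=G_0+\sum_{l\geq1}(G_l+G_l^*)$. We claim that there is $\delta>0$, depending only on $r$ and $\alpha$, such that
\begin{align}\label{two levels}
n(2^{-\delta l}\lambda,G_{j,l})\lesssim2^{-\delta l}\lambda^{-r}(Q_j+Q_{j-l}).
\end{align}
For fixed $l$ the sum defining $G_l$ is orthogonal. Hence \eqref{two levels} yields
\begin{align*}
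n\Big(2\lambda\sum_{l\geq0}2^{-\delta l},V^{\frac12}K_0V^{\frac12}\Big)\leq2\sum_{l\geq0}\sum_jn(2^{-\delta l}\lambda,G_{j,l})\lesssim\lambda^{-r}\sum_jQ_j,
\end{align*}
and the proposition follows from \eqref{BS}.

To prove \eqref{two levels} we apply \eqref{splitting} with $E=E_j$, $F=E_{j-l}$, $\eta=0$ and
\begin{align*}
\eps=2^{j-\frac{3l}4}\lambda^{-1}.
\end{align*}
Since $C_0^\alpha\sqrt{M(E_j)M(E_{j-l})}=2^{-(j-l/2)r}\sqrt{Q_jQ_{j-l}}$, the remainder satisfies
\begin{align*}
\|2^{j-\frac l2}G\|_{\Sch^\alpha}^\alpha\lesssim\big(2^{-\frac l4}\lambda^{-1}\big)^{r-\alpha}\sqrt{Q_jQ_{j-l}}.
\end{align*}
Consequently,
\begin{align}\label{far}
n\big(\tfrac122^{-\delta l}\lambda,\,2^{j-\frac l2}G\big)\lesssim2^{(\delta\alpha-\frac{r-\alpha}4)l}\lambda^{-r}(Q_j+Q_{j-l}).
\end{align}
Each damped term factorizes as $2^{j-l/2}\one_{E_j}K_{m\eps}\one_{E_{j-l}}=B_1B_2$, where
\begin{align*}
B_1=2^{\frac j2}\one_{E_j}K_{m\eps}^{\frac12},\qquad B_2=2^{\frac{j-l}2}K_{m\eps}^{\frac12}\one_{E_{j-l}}.
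\end{align*}
Lemma \ref{lemma damping} gives $\|B_2\|^2\leq2^{1-l/4}\lambda$, and \eqref{one level} gives $n(\tau,B_1B_1^*)\lesssim\tau^{-r}Q_j$ for all $\tau>0$. With $\tau=2^{-N-1}2^{-\delta l}\lambda$ we get
\begin{align}\label{near}
n(\tau,B_1B_2)\leq n\big(\tau^2\,2^{\frac l4-1}\lambda^{-1},B_1B_1^*\big)\lesssim2^{(2\delta-\frac14)rl}\lambda^{-r}Q_j.
\end{align}
If $\delta$ is small enough, both powers of $2$ on the right of \eqref{far} and \eqref{near} are at most $2^{-\delta l}$. Adding \eqref{far} and the $N$ bounds \eqref{near} proves \eqref{two levels}.
\end{proof}

To pass from weak to strong bounds we use a Marcinkiewicz type argument.

\begin{lemma}[Interpolation]\label{lemma interpolation}
Let $V\mapsto S_V$ be a linear operator-valued map such that $n(\lambda,S_V)\leq C_1\lambda^{-r_i}[V]_{r_i,\kappa_i}$ for $i=0,1$, all $\lambda>0$ and all simple $V$, where $r_0\neq r_1$. If $(r,\kappa)$ lies strictly between $(r_0,\kappa_0)$ and $(r_1,\kappa_1)$, then $\|S_V\|_{\Sch^r}^r\lesssim C_1[V]_{r,\kappa}$.
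\end{lemma}

\begin{proof}
Fix $\lambda$ and put $b_i=(2^j/\lambda)^{r_i}|E_j(t)|^{\kappa_i}$. Let $V_0$ be the restriction of $V$ to those $(t,x)\in E_j$, $j\in\Z$, for which $b_0\leq b_1$, and let $V_1=V-V_0$. Both potentials are simple, so
\begin{align*}
n(2\lambda,S_V)\leq n(\lambda,S_{V_0})+n(\lambda,S_{V_1})\leq C_1\sum_j\int_\R\min(b_0,b_1)\rd t.
\end{align*}
Multiply by $\lambda^{r-1}$ and integrate, using $\int_0^\infty\lambda^{r-1}\min(b_0,b_1)\rd\lambda\lesssim2^{jr}|E_j(t)|^\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
The kernel of $\e^{\I t\Delta}$ has modulus $(4\pi|t|)^{-d/2}$, so \eqref{dispersive} holds with $\sigma=d/2$ and $\theta=1$. Let $r=p'$, $a=q'$ and $\kappa=r/a$. The assumptions of the theorem say that $r=1+d\kappa/2$ and $2\leq\kappa<\infty$, with $\kappa=2$ precisely when $q=(d+1)/(d-1)$. Since $d\geq2$ we have $r>\kappa$, so Proposition \ref{prop main} applies for every $\kappa\geq2$. Together with \eqref{modular} it gives the first bound in \eqref{dual bounds}. If $\kappa>2$, then Lemma \ref{lemma interpolation} with $\kappa_0=2$ and $\kappa_1=2\kappa$ gives the second.
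\end{proof}

\begin{remark}
The dimension enters only through the condition $r>\kappa$, which fails at the endpoint if $d=1$, in agreement with the counterexample of \cite{BHLNS}. The same proof applies to any family of contractions for which the kernel of $U(t)U(t')^*$ is bounded by $C|t-t'|^{-\sigma}$ with $\sigma>1/2$. It gives \eqref{main} for $1/p+\sigma/q=\sigma$, $p>1$ and $q<\infty$, with the endpoint $(2\sigma+1)/(2\sigma-1)$ in place of $(d+1)/(d-1)$.
\end{remark}

\section{Consequences of Theorem \ref{thm main}}

If $\gamma=\sum_i\nu_i|f_i\rangle\langle f_i|\geq0$ is trace class, we call the function inside the norm on the left of \eqref{ONS} or \eqref{wave} the \emph{density} of $\gamma$. It depends linearly on $\gamma$.

The endpoint Strichartz estimate for the kinetic transport equation is false \cite{BBGL}. A semiclassical limit, of the kind used in \cite{BHLNS}, shows that its restricted type version is true for $d\geq2$.

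\begin{corollary}
Let $d\geq2$, $p=(d+1)/d$ and $q=(d+1)/(d-1)$. Then
\begin{align*}
\Big\|\int_{\R^d}F(x-tv,v)\rd v\Big\|_{L^p_tL^q_x}\lesssim\|F\|_{L^{p,1}(\R^{2d})}.
\end{align*}
\end{corollary}

\begin{proof}
It is enough to consider $F=\one_\Omega$ with $\Omega$ bounded. Denote the integral on the left by $\varrho(t,x)$. With $g_{y,\xi}(x)=\pi^{-d/4}\e^{\I\xi\cdot x-|x-y|^2/2}$ put
\begin{align}\label{coherent}
\gamma_\Omega=(2\pi)^{-d}\int_\Omega|g_{y,\xi}\rangle\langle g_{y,\xi}|\rd y\rd\xi.
\end{align}
Then $0\leq\gamma_\Omega\leq1$ and $\tr\gamma_\Omega=(2\pi)^{-d}|\Omega|$. The eigenvalues of $\gamma_\Omega$ therefore satisfy $\|\nu\|_{\ell^{p,1}}\lesssim|\Omega|^{1/p}$. Moreover, $|\e^{\I t\Delta}g_{y,\xi}(x)|^2=\varphi_t(x-y-2t\xi)$, where $\varphi_t$ is a centered Gaussian probability density. It follows that the density of $\gamma_{L\Omega}$ at $(t,Lx)$ is $(2\pi)^{-d}L^d(\varphi_{t,L}*\varrho(2t,\cdot))(x)$, where $\varphi_{t,L}=L^d\varphi_t(L\,\cdot)$. Since $d+d/q=2d/p$, the powers of $L$ in \eqref{main} cancel and
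\begin{align*}
\|\varphi_{t,L}*\varrho(2t,\cdot)\|_{L^p_tL^q_x}\lesssim|\Omega|^{\frac1p}.
\end{align*}
Now let $L\to\infty$ and use Fatou's lemma.
\end{proof}

Schatten bounds for scattering by time-dependent potentials were obtained in \cite{FLLS,FS1} for $a>(d+1)/2$. We can now treat smaller $a$.

\begin{corollary}
Let $d\geq2$, $2/r+d/a=2$, $d/2<a\leq(d+1)/2$ and $V\in L^r_tL^a_x$. Let $S$ be the scattering operator of $\I\partial_tu=-\Delta u+V(t,x)u$. Then $S-1\in\Sch^r$ if $a<(d+1)/2$, and $\mu_i(S-1)=\mathcal O(i^{-1/(d+1)})$ if $a=(d+1)/2$.
\end{corollary}

\begin{proof}
Let $Af=|V|^{1/2}\e^{\I t\Delta}f$, and let $B$ be the operator with kernel
\begin{align*}
\one_{\{t'<t\}}|V(t)|^{\frac12}\e^{\I(t-t')\Delta}|V(t')|^{\frac12}\sgn V(t').
\end{align*}
The inhomogeneous Strichartz estimate \cite{KT} gives $\|B\|\lesssim\|V\|_{L^r_tL^a_x}$. Divide $\R$ into finitely many intervals on which the norm of $V$ is small. Then $1+\I B$ is block triangular with invertible diagonal blocks, and hence is invertible. Duhamel's formula gives
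\begin{align*}
S-1=-\I A^*\sgn(V)(1+\I B)^{-1}A.
\end{align*}
Since $A^*A=T_{|V|}$, the claim follows from \eqref{dual bounds}.
\end{proof}

\section{A sharp bound for the wave equation}\label{sec wave}

Here we prove the sufficiency part of Theorem \ref{thm wave}. Necessity is shown in Examples \ref{ex translation} and \ref{ex semiclassical}. Throughout this section $d\geq3$, $\sigma=(d-1)/2$, and $T_V$ is formed with $U(t)=\e^{\I t|D|}$. In terms of $r=p'$, $a=q'$ and $\kappa=r/a$, the assumptions read
\begin{align}\label{wave exponents}
r>\max(1,\kappa),\qquad r-1\leq\sigma\kappa,\qquad 2sr=d\kappa-r+1,
\end{align}
and $0<s<d/2$. The inequality $p<d/(d-2s)$ is equivalent to $r-1<d(\kappa-1)$.

Let $P_k=\chi(2^{-k}|D|)$, where $\chi\in C_c^\infty((1/2,2))$, $0\leq\chi\leq1$ and $\sum_kP_k=1$. Put
\begin{align*}
S_V=\sum_k2^{-2sk}P_kT_VP_k.
\end{align*}
We may restrict $k$ to a finite range, as our bounds will not depend on it. The terms with $k$ of equal parity form an orthogonal sum. The $\ell^2$-valued Littlewood--Paley inequality in $L^{2q}$ gives, for $\nu_i\geq0$ and each $t$,
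\begin{align*}
\Big\|\sum_i\nu_i\big|U(t)|D|^{-s}f_i\big|^2\Big\|_{L^q}\lesssim\Big\|\sum_k2^{-2sk}\sum_i\nu_i|U(t)P_kf_i|^2\Big\|_{L^q},
\end{align*}
compare \cite{Sa}. As in \eqref{duality}, the case $\beta=p$ of \eqref{wave} therefore follows from
\begin{align}\label{wave dual}
\|S_V\|_{\Sch^r}\lesssim\|V\|_{L^r_tL^a_x}\qquad\mbox{for simple }V.
\end{align}
By scaling, $P_kT_VP_k$ is unitarily equivalent to $2^{-k}P_0T_{V_k}P_0$, where $V_k(t,x)=V(2^{-k}t,2^{-k}x)$.

The gain over the dispersive estimate comes from the concentration of the wave kernel near a sphere. Let $\omega_t$ be the convolution kernel of $U(t)P_0^2$. Let $\phi_l=2^{-ld}\phi(2^{-l}\cdot)$, where $\phi=c\langle x\rangle^{-d-1}$ and $\int\phi=1$.

\begin{lemma}[Spherical averages]\label{lemma spheres}
Let $X,Y\subset\R^d$ be bounded and measurable, and put $Z=|t|^{-(d-1)}|X||Y|$. Then, for $l\geq-2$,
\begin{align}
\langle\one_X,|\omega_t|^2*\one_Y\rangle&\lesssim\min\big(Z,Z^{\frac d{d+1}}\big),\label{sphere 1}\\
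\langle\one_X,|\omega_t|^2*\phi_l*\phi_l*\one_Y\rangle&\lesssim\min\big(2^{-l}Z,Z^{\frac d{d+1}}\big).\label{sphere 2}
\end{align}
\end{lemma}

\begin{proof}
Stationary phase gives the standard bound
\begin{align}\label{wave kernel}
|\omega_t(x)|^2\lesssim\langle t\rangle^{-(d-1)}\langle|x|-|t|\rangle^{-2}.
\end{align}
This contains the bound by $Z$ in \eqref{sphere 1}. Let $\Sigma_R$ denote surface measure on the sphere of radius $R$. Then \eqref{wave kernel} says that
\begin{align*}
|\omega_t|^2\rd x\lesssim\langle t\rangle^{-(d-1)}\int_0^\infty\langle R-|t|\rangle^{-2}\,\Sigma_R\rd R.
\end{align*}
By Littman's theorem \cite{Li}, convolution with $\Sigma_1$ is bounded from $L^{(d+1)/d}$ to $L^{d+1}$. By scaling, the norm for $\Sigma_R$ is a constant multiple of $R^{(d-1)/(d+1)}$. Hence convolution with $|\omega_t|^2$ has norm $\lesssim\langle t\rangle^{-d(d-1)/(d+1)}$ between these spaces. This gives the bound by $Z^{d/(d+1)}$ in both \eqref{sphere 1} and \eqref{sphere 2}. Finally, $\Sigma_R(B(x,\rho))\lesssim\rho^{d-1}$ uniformly in $R$, $x$ and $\rho$. Thus $\|\Sigma_R*\phi_l\|_\infty\lesssim2^{-l}$, which gives the remaining bound.
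\end{proof}

Call a pair $(r_1,\kappa_1)$ \emph{good} if $n(\lambda,P_0T_VP_0)\lesssim\lambda^{-r_1}[V]_{r_1,\kappa_1}$ for all $\lambda>0$ and all simple $V$.

\begin{lemma}[Good pairs]\label{lemma good}
The following pairs are good:
\begin{itemize}
\item[(a)] $(1,1)$;
\item[(b)] $(1+\sigma\kappa_1,\kappa_1)$ with $\kappa_1\geq2d/(d+1)$;
\item[(c)] $(1+\sigma_1\kappa_1,\kappa_1)$ with $1\leq\sigma_1\leq\sigma$ and $\kappa_1\geq2$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) holds because $\tr P_0T_VP_0$ is a constant multiple of $\iint V$. The left side of \eqref{sphere 1} is the squared Hilbert--Schmidt norm of $\one_XU(t)P_0^2\one_Y$. Hence $U(t)P_0$ satisfies \eqref{dispersive} for every $\theta\in[d/(d+1),1]$. For (b) we apply Proposition \ref{prop main} with $\theta=\min(1,\kappa_1/2)$. Then $\alpha=\max(2,\kappa_1)$, and $\alpha<1+\sigma\kappa_1$ since $\sigma\geq1$ and $\kappa_1>1$. For (c) we note that, by \eqref{wave kernel}, the bound \eqref{dispersive} also holds with $\theta=1$ and with $\sigma_1$ in place of $\sigma$.
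\end{proof}

\begin{proof}[Proof of Theorem \ref{thm wave}, sufficiency]
\emph{Step 1: $r-1<d(\kappa-1)$ and $r-1<\sigma\kappa$.} Put $\Lambda=(r-1)/(\kappa-1)\in(1,d)$ and consider the half-line $r_1=1+\Lambda(\kappa_1-1)$, $\kappa_1>\kappa$. It contains a good pair $(r_1,\kappa_1)$. Indeed, if $\Lambda>\sigma$, then $\kappa_1=\Lambda/(\Lambda-\sigma)$ gives a pair of type (b), and if $\Lambda\leq\sigma$, then every large $\kappa_1$ gives a pair of type (c). Thus $(r,\kappa)$ lies strictly between $(r_0,\kappa_0)=(1,1)$ and $(r_1,\kappa_1)$. By scaling,
\begin{align*}
n(2^{2sk}\lambda,P_kT_VP_k)\lesssim2^{ke_i}\lambda^{-r_i}[V]_{r_i,\kappa_i},\qquad e_i=d\kappa_i-r_i+1-2sr_i.
\end{align*}
The expression for $e_i$ is affine in $(r_i,\kappa_i)$ and vanishes at $(r,\kappa)$. Since $e_0=d-2s>0$, it follows that $e_1<0$. For each $k$ we split $V$ as in the proof of Lemma \ref{lemma interpolation}, according to which of the numbers $2^{ke_0}b_0$ and $2^{ke_1}b_1$ is smaller. Summing two geometric series, as in Bourgain's trick \cite{Bo}, we obtain
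\begin{align}\label{summation}
n(4\lambda,S_V)\lesssim\sum_j\int_\R\sum_k\min(2^{ke_0}b_0,2^{ke_1}b_1)\rd t\lesssim\lambda^{-r}[V]_{r,\kappa}.
\end{align}
The conditions of this step are open. Hence \eqref{summation} holds, for the same operator $S_V$, at all nearby points of the line $2sr=d\kappa-r+1$ with $s$ fixed. Now \eqref{wave dual} follows from Lemma \ref{lemma interpolation} and \eqref{modular}.

\emph{Step 2: $r-1<d(\kappa-1)$ and $r-1=\sigma\kappa$.} Here $\kappa>2d/(d+1)$, and $r>\max(a,2)$. For $l\geq-2$ consider the contractions
\begin{align*}
(U_l(t)f)(x,y)=\phi_l(y)^{\frac12}(U(t)P_0f)(x+y),
\end{align*}
with $\mathcal K=L^2(\R^d_y)$. They satisfy $\int U_l(t)^*V(t)U_l(t)\rd t=P_0T_{V*\phi_l}P_0$, where the convolution is in $x$. The left side of \eqref{sphere 2} is the squared Hilbert--Schmidt norm of $\one_XU_l(t)U_l(0)^*\one_Y$. Taking a geometric mean in \eqref{sphere 2}, we see that $U_l$ satisfies \eqref{dispersive} for every $\theta\in(d/(d+1),1]$ with $C_0\lesssim2^{-cl}$, where $c=c(\theta)>0$. We apply Proposition \ref{prop main} as in Lemma \ref{lemma good} (b), for two exponents $\kappa_0,\kappa_1$ with $2d/(d+1)<\kappa_0<\kappa<\kappa_1$. Lemma \ref{lemma interpolation} then gives, with a new $c>0$,
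\begin{align}\label{gain}
\|P_0T_{W*\phi_l}P_0\|_{\Sch^r}\lesssim2^{-cl}\|W\|_{L^r_tL^a_x},\qquad W\geq0.
\end{align}

We now decompose $V$ in spatial frequency. The function $P_{-l}V$ is reproduced by convolution with a kernel that is bounded by a multiple of $\phi_l$. Thus $|P_{-l}V|\lesssim|P_{-l}V|*\phi_l$, and \eqref{gain} yields, after scaling,
\begin{align*}
2^{-2sk}\|P_kT_{P_{k-l}V}P_k\|_{\Sch^r}\lesssim2^{-cl}\|P_{k-l}V\|_{L^r_tL^a_x},\qquad l\geq-2.
\end{align*}
For $l\leq-3$ the operator on the left vanishes, by Fourier support considerations. Therefore
\begin{align*}
\|S_V\|_{\Sch^r}^r\lesssim\sum_k\Big(\sum_{l\geq-2}2^{-cl}\|P_{k-l}V\|_{L^r_tL^a_x}\Big)^r\lesssim\int_\R\sum_k\|P_kV(t)\|_{L^a}^r\rd t.
\end{align*}
Since $1<a<\infty$ and $r\geq\max(a,2)$, the Littlewood--Paley inequality shows that the last sum is $\lesssim\|V(t)\|_{L^a}^r$. This proves \eqref{wave dual}.

\emph{Step 3: $p\geq d/(d-2s)$.} Put $\tau_*=1/p+2s/d\leq1$. Then $\tau_*>1/p$, and $\tau_*=1-1/q+(1-1/d)/p>1-1/q$. For $\tau$ slightly smaller than $\tau_*$ define $p_1,q_1\in(1,\infty)$ and $s_1$ by
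\begin{align*}
\Big(\frac1p,\,1-\frac1q,\,s\Big)=\tau\Big(\frac1{p_1},\,1-\frac1{q_1},\,s_1\Big).
\end{align*}
These exponents satisfy the assumptions of the theorem, and $p_1<d/(d-2s_1)$. By Steps 1 and 2, \eqref{wave} holds for them with $\beta=p_1$.

By approximation it suffices to consider a finite orthonormal system with Fourier supports in a compact annulus. Consider the analytic family of maps
\begin{align*}
(z_i)\mapsto\big(z_iU(t)|D|^{-\zeta s_1}f_i\big)_i,\qquad0\leq\re\,\zeta\leq1.
\end{align*}
Imaginary powers of $|D|$ preserve orthonormality. Hence these maps are uniformly bounded from $\ell^2$ to $L^\infty_tL^2_x\ell^2$ if $\re\,\zeta=0$, and from $\ell^{2p_1}$ to $L^{2p_1}_tL^{2q_1}_x\ell^2$ if $\re\,\zeta=1$. Stein's interpolation theorem at $\zeta=\tau$ gives \eqref{wave} with $1/\beta'=\tau/p_1'=\tau-1/p$. Letting $\tau\uparrow\tau_*$ we obtain every $\beta<d/(d-2s)$.
\end{proof}

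\begin{remark}
The argument leading to \eqref{summation} also applies to $\e^{\I t\Delta}$, with the good pairs $(1,1)$ and $(d+1,2)$ and with $e_i=d\kappa_i-2(r_i-1)-2sr_i$. It shows that for $d\geq2$, $0<s<d/2$, $p=(d+1)/(d-2s)$ and $q=dp/(d-1)$, the first bound in \eqref{main} holds with $|D|^{-s}f_i$ in place of $f_i$. These are the critical exponents at which the $\ell^p$ bound was shown to fail in \cite{BHLNS}.
\end{remark}

\section{Examples}

The following constructions are variants of those in \cite{FLLS,FS2,BHLNS,BLN}. We include them so that the sharpness of our results can be checked directly.

\begin{example}\label{ex translation}
We show that $\beta\leq p$ is necessary in both \eqref{ONS} and \eqref{wave}. Let $U(t)$ be the corresponding group, and let $f$ be a unit vector with $\widehat f\in C_c^\infty(\R^d\setminus\{0\})$. Put
\begin{align*}
\gamma=\sum_{m=1}^N|U(-mL)f\rangle\langle U(-mL)f|.
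\end{align*}
Since $U(t)\to0$ weakly as $|t|\to\infty$, we have $\|\gamma\|\leq2$ for large $L$, and thus $\|\gamma\|_{\Sch^\beta}\leq2N^{1/\beta}$. On each of the $N$ time intervals $[mL,mL+1]$, the $L^q$ norm of the density of $\gamma$ is bounded below by a positive constant. Hence the estimate would imply $N^{1/p}\leq CN^{1/\beta}$ for all $N$.
\end{example}

\begin{example}\label{ex Lorentz}
We show that at $q=(d+1)/(d-1)$ the space $\ell^{p,1}$ in \eqref{main} cannot be replaced by $\ell^{p,\tau}$ with $\tau>1$. Let $V$ be the indicator function of $[0,2]\times B(0,3)$. Such a bound would imply $\mu_i(T_V)=o(i^{-1/(d+1)})$ by duality. For $R\geq1$ let
\begin{align*}
\Omega=\{(y,\xi):|\xi|\leq R,\ |y+2t\xi|\leq1\mbox{ for some }t\in[0,1]\},
\end{align*}
so that $|\Omega|\approx R^{d+1}$. For $(y,\xi)\in\Omega$, the center of the wave packet $\e^{\I t\Delta}g_{y,\xi}$ stays in the support of $V$ for a time at least $1/R$. The operator \eqref{coherent} therefore satisfies $\tr\gamma_\Omega T_V\gtrsim R^d$. Since $0\leq\gamma_\Omega\leq1$ and $\tr\gamma_\Omega\lesssim R^{d+1}$, it follows that
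\begin{align*}
\sum_{i\leq CR^{d+1}}\mu_i(T_V)\gtrsim R^d,
\end{align*}
which is a contradiction.
\end{example}

\begin{example}\label{ex semiclassical}
We show that \eqref{wave} fails for $\beta\geq d/(d-2s)$. Let $\gamma_k=P_k\one_{B(0,1)}P_k$. Then $0\leq\gamma_k\leq1$ and $\tr\gamma_k\approx2^{kd}$. Put
\begin{align*}
\gamma=\sum_{k=2,4,\dots,2N}2^{-k(d-2s)}\gamma_k.
\end{align*}
The sum is orthogonal, so $\|\gamma\|_{\Sch^\beta}\lesssim N^{1/\beta}$. The density of $\gamma_k$ is $\one_{B(0,1)}*|L_k(t)|^2$, where $L_k(t)$ is the convolution kernel of $\e^{\I t|D|}|D|^{-s}P_k$. For $|t|\leq1$ and $k\geq0$, Plancherel's theorem gives
\begin{align*}
\|L_k(t)\|_{L^2}^2\approx2^{k(d-2s)},\qquad\big\||x|L_k(t)\big\|_{L^2}\lesssim\|L_k(t)\|_{L^2}.
\end{align*}
Hence, for $|t|\leq1$, the density of $\gamma$ has mass $\gtrsim N$ in a fixed ball. The bound \eqref{wave} would imply $N\lesssim N^{1/\beta}$, which is impossible because $\beta>1$. This completes the proof of Theorem \ref{thm wave}.
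\end{example}

\end{document}
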